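\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}

\title{A virial proof of finite-time blow-up for generalized
Korteweg--de Vries equations with exponential nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the focusing nonlinear Schr\"odinger equation, the virial identity turns a
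condition on the energy into finite-time blow-up. Finding such an argument for
generalized Korteweg--de Vries equations is a long-standing problem. We solve it
for convex nonlinearities of exponential growth, including
$u_t+u_{xxx}+(e^u)_x=0$. On the line and on the circle, every $H^1$ solution whose
energy is sufficiently negative in terms of its mass blows up in finite time. No
spatial decay or closeness to a solitary wave is assumed.

On the line we also find the exact threshold below the action of a fast solitary
wave $Q_c$. Under a mild bound on the mass, such a solution blows up if and only
if its initial maximum exceeds that of $Q_c$. In particular, the solution with
datum $\lambda Q_c$ blows up for every $\lambda>1$. The proof uses a cubic
interaction functional that is bounded in terms of the mass alone.

For pure powers $u^p$ we do not prove blow-up. For large even $p$, the method shows
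that solutions on the unstable side of a solitary wave exceed $(p-1)/6$ times its
amplitude.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Generalized KdV with exponential nonlinearity}
We study real-valued solutions of
\begin{equation}\label{eq:gkdv}
\left\{
\begin{array}{ll}
\partial_tu+\partial_x\bigl(\partial_x^2u+f(u)\bigr)=0,&x\in\Omega,\\
u(0,x)=u_0(x),
\end{array}
\right.
\end{equation}
where $\Omega=\R$ or $\Omega=\T=\R/\mathbb Z$. With $F(s):=\int_0^sf$, the flow
preserves
\[
M(u):=\int_\Omega u^2\dd x,\qquad
E(u):=\int_\Omega\Bigl(\frac12u_x^2-F(u)\Bigr)\dd x .
\]
Our hypotheses are the following, for some $s_*>0$ and $\kappa>1$.
\begin{itemize}
\item[(F1)] $f\in C^\infty(\R)$ is convex, $f(0)=f'(0)=0$, and $f(s)>0$ for $s>0$.
\item[(F2)] The function $q(s):=sf(s)/F(s)$ is nondecreasing for $s\ge s_*$.
\item[(F3)] $F(s)^2\le F(\kappa s)$ for $s\ge s_*$.
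\end{itemize}
Condition (F2) holds if $f$ is an entire function with nonnegative Taylor
coefficients, because $\log F(e^y)$ is then convex in $y$. Condition (F3) holds if
$s^{-\gamma}\log F(s)$ has a finite positive limit at $+\infty$ for some $\gamma>0$.
Examples satisfying all three conditions are
\begin{equation}\label{eq:examples}
e^s-1-s,\qquad \cosh s-1,\qquad e^{s^2}-1,\qquad s^{2j}e^{s^2}\quad(j\ge1).
\end{equation}
The first one gives the equation $u_t+u_{xxx}+(e^u)_x=0$, written in a frame moving
at unit speed. For $u_0\in H^1(\Omega)$ we denote by $(T_-,T_+)$ the lifespan of the
solution given by Proposition~\ref{prop:local}.

Let $\Omega=\R$. For every $c>0$ there is a solitary wave $Q_c(x-ct)$, where $Q_c$
is the positive even decaying solution of $Q_c''+f(Q_c)=cQ_c$. Its amplitude
$A_c:=\max Q_c$ is the positive root of $2F(A)=cA^2$. The corresponding action is
\[
S_c(u):=E(u)+\frac c2M(u).
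\]
Our first theorem decides between global existence and blow-up below the action of
$Q_c$.

\begin{theorem}[Sharp threshold for blow-up]\label{thm:threshold}
Assume \textup{(F1)--(F3)}. There is $c_0>0$, depending only on $f$, with the
following property. Let $c\ge c_0$, and let $u_0\in H^1(\R)$ satisfy
\begin{equation}\label{eq:sub}
S_c(u_0)<S_c(Q_c),\qquad M(u_0)\le A_c^2 .
\end{equation}
Then $\sup u_0\ne A_c$, and the following hold.
\begin{enumerate}
\item[\textup{(i)}] If $\sup u_0<A_c$, the solution is global and bounded in $H^1(\R)$.
\item[\textup{(ii)}] If $\sup u_0>A_c$, then $T_-$ and $T_+$ are finite, and
\begin{equation}\label{eq:blowup}
\|u_x(t)\|_{L^2}\to\infty,\qquad \sup_xu(t,x)\to\infty\qquad(t\to T_\pm).
\end{equation}
Moreover, $\int_{T_-}^{T_+}\|u_x(t)\|_{L^2}^2\dd t<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
As $c\to\infty$ we have $A_c\to\infty$ and $M(Q_c)\to0$; see
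Lemma~\ref{lem:soliton}. The second condition in \eqref{eq:sub} therefore allows
masses far larger than that of the solitary wave.
\end{remark}

\begin{corollary}[Instability by blow-up]\label{cor:instability}
Assume \textup{(F1)--(F3)}, and let $c$ be sufficiently large. The solution with
datum $\lambda Q_c$ is global for $0<\lambda\le1$. For every $\lambda>1$ it blows up
in finite time in both directions.
\end{corollary}

\subsection{Negative energy on the line and on the circle}
The next criterion involves only the conserved quantities, and it also applies to
periodic solutions.

\begin{theorem}[Blow-up at negative energy]\label{thm:energy}
Assume \textup{(F1)--(F3)}. Let $\Omega=\R$, or let $\Omega=\T$ and $f$ be entire.
For every $m>0$ there is $E_*>0$ such that every $u_0\in H^1(\Omega)$ with
$M(u_0)\le m$ and $E(u_0)\le-E_*$ satisfies
\[
T_+-T_-\le\frac{M(u_0)^{3/2}}{|E(u_0)|},
\]
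and \eqref{eq:blowup} holds.
\end{theorem}

Such data exist at every positive mass: take $\lambda^{1/2}\varphi(\lambda x)$, with
$\varphi\ge0$ a nonzero bump function and $\lambda$ large. One cannot take $E_*=0$ in
general, since positive constants on $\T$ are stationary and have negative energy.
On the line, the sign of the energy does suffice if the mass is small and $f$
vanishes to high order at the origin.

\begin{corollary}\label{cor:small}
Assume \textup{(F1)--(F3)} and $f(s)=O(|s|^5)$ as $s\to0$. There is $m_0>0$ such that
every $u_0\in H^1(\R)$ with $M(u_0)\le m_0$ and $E(u_0)<0$ gives a solution that
blows up in finite time in both directions.
\end{corollary}

\subsection{Pure powers}
An even power $f(s)=s^p$ satisfies (F1) and (F2), but not (F3). In this case we
obtain only a finite amount of growth. Whether all negative-energy solutions blow up
for a supercritical pure power is not decided here.

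\begin{theorem}[Growth of the amplitude]\label{thm:power}
Let $f(s)=s^p$ with $p$ even, let $c>0$, and let $u_0\in H^1(\R)$. Suppose that either
\begin{enumerate}
\item[\textup{(a)}] $p\ge8$ and $S_c(u_0)<0$; or
\item[\textup{(b)}] $p\ge5000$, $S_c(u_0)<S_c(Q_c)$, and $\sup u_0>A_c$.
\end{enumerate}
Then $\sup_xu(t,x)>\frac{p-1}6A_c$ for some $t\in[0,T_+)$.
\end{theorem}

There is no restriction on the mass in this statement. The number $5000$ has not
been optimized.

\subsection{Earlier results and our contribution}
Kato~\cite{Kato} treated \eqref{eq:gkdv} for general smooth $f$ and proved global
existence when the focusing growth is less than quintic. Kenig--Ponce--Vega~\cite{KPV}
developed the low-regularity theory for powers. For $p>5$,
Farah--Linares--Pastor~\cite{FLP} proved global existence on the small-gradient side
of the ground state. Part (i) of Theorem~\ref{thm:threshold} is an elementary
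statement of the same kind. The new content is part (ii).

Bona--Souganidis--Strauss~\cite{BSS} proved that supercritical solitary waves are
orbitally unstable. The computations of Bona--Dougalis--Karakashian--McKinney~\cite{BDKM}
indicate that this instability ends in blow-up. For $p=5$, Merle~\cite{Merle} proved
blow-up in finite or infinite time for negative-energy data whose mass is slightly
above that of the solitary wave. Martel--Merle~\cite{MM} obtained finite-time blow-up
under an additional decay assumption, and Martel--Merle--Rapha\"el~\cite{MMR}
described the dynamics near the solitary wave. For $p$ slightly larger than $5$,
Koch~\cite{Koch} constructed self-similar profiles and Lan~\cite{Lan} proved stable
self-similar blow-up. These results are perturbative around a fixed profile. The
periodic blow-up solutions of Bona--Weissler~\cite{BW} are complex-valued.

For Schr\"odinger and wave equations, the arguments of Glassey~\cite{Glassey},
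Payne--Sattinger~\cite{PS} and Berestycki--Cazenave~\cite{BC} give blow-up without
any description of the singularity. To our knowledge, Theorems~\ref{thm:threshold}
and~\ref{thm:energy} are the first results of that type for real solutions of
\eqref{eq:gkdv}. The division of a sublevel set of the action into two invariant
parts follows \cite{PS,BC}.

Our functional pairs two local conservation laws, as do the bilinear virial
identities of Planchon--Vega~\cite{PV}. For gKdV, the mass and energy densities were
paired by Tao~\cite{Tao} and Dodson~\cite{Dodson} in the defocusing case. Recently,
Zhang--Liu--Li~\cite{ZLL} used a nonlinear function of the cumulative mass and energy
to prove scattering below the ground state for $p=5$. We pair the densities $u$ and
$u^2$ instead. Without dispersion, the resulting expression is the determinant in
Tartar's compensated compactness method~\cite{Tartar}. Interaction identities of this
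form were used to prove regularity and a priori bounds by Golse--Perthame~\cite{GP}
and Goldman--Josien--Otto~\cite{GJO}. Here we show that, for rapidly growing $f$,
energy conservation controls the additional term produced by dispersion, and that it
does so up to the action of the solitary wave.

\subsection{Road map}
\textit{The virial functional.}
Let $k_R$ be a truncation of $\frac12\operatorname{sgn}x$ at distance $R$, and set
\[
\cV_R(u):=\int u^2\,(k_R*u)\dd x .
\]
This quantity is bounded by $R^{1/2}M(u)^{3/2}$. Up to an error that is small for
large $R$, its time derivative is
\begin{equation}\label{eq:D}
\cD(u):=\int\bigl(P(u)-3uu_x^2\bigr)\dd x,\qquad P(s):=s^2f(s)-2sF(s).
\end{equation}
A positive lower bound for $\cD$ along a solution therefore limits its lifespan.
Convexity of $f$ gives $P\ge0$. Thus both terms of \eqref{eq:D} have the favorable
sign where $u<0$, and no positivity of the solution is needed.

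\textit{Large amplitude.}
Let $H=\sup u$. The unfavorable term is at most $3H\int u_x^2$, and the energy bounds
it by a multiple of $H\int F(u_+)$. Condition (F3) forces half of $\int F(u_+)$ to
come from points where $u$ is comparable to $H$. At those points $P=(q-2)uF$ is much
larger than $HF$, because $q(s)\to\infty$.

\textit{Moderate amplitude.}
Since $\cD(Q_c)=0$, no constant can be lost near the solitary wave. We choose a small
$\tau>0$, depending on $H$, for which the density of $S_c+\tau\cD$ is nonnegative.
Its integral is then bounded below by a one-variable integral over the values of $u$.
The substitution $s\mapsto s/(1+\tau s)$ compares this integral with $S_c(Q_c)$ and
gives $S_c(u)+\tau\cD(u)\ge S_c(Q_c)$.

\subsection{Organization}
Section~\ref{sec:tools} contains the properties of $f$ and $Q_c$ that we need, and the
local theory. The virial identity is derived in Section~\ref{sec:virial}, and the two
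lower bounds for $\cD$ are proved in Section~\ref{sec:lower}.
Section~\ref{sec:blowup} combines them to prove Theorems~\ref{thm:threshold}
and~\ref{thm:energy} and their corollaries. Pure powers are treated in
Section~\ref{sec:power}.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item Spatial integrals are over $\Omega$, and $v_+:=\max(v,0)$.
\item For $v\in H^1(\Omega)$ we write $X(v):=\int v_x^2$ and $Y(v):=\int F(v_+)$.
\item We set $g(s):=2F(s)/s^2$, which is smooth with $g(0)=0$, and
$\Gamma(s):=s^2g'(s)$.
\item We write $d(c):=S_c(Q_c)$. Constants may always depend on $f$.
\end{itemize}

\section{Elementary tools and local solutions}\label{sec:tools}

\subsection{The nonlinearity}
Direct differentiation gives
\begin{equation}\label{eq:relations}
P(s)=\tfrac12s^4g'(s),\qquad\text{and for }s>0,\qquad
P(s)=(q(s)-2)\,sF(s),\quad \frac{sg'(s)}{g(s)}=q(s)-2 .
\end{equation}

\begin{lemma}\label{lem:f}
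Assume \textup{(F1)}.
\begin{enumerate}
\item[\textup{(i)}] We have $f\ge0$, $P\ge0$ and $g'\ge0$ on $\R$, and $F\le0$ on
$(-\infty,0]$. On $(0,\infty)$, the function $\Gamma$ is positive and nondecreasing,
and $f(s)/s$ is strictly increasing.
\item[\textup{(ii)}] For every $b\ge1$ there is $C_b$ such that
\[
|sf(s)|+|F(s)|+f(s)\le\frac3bP(s)+C_bs^2\qquad(s\in\R).
\]
\item[\textup{(iii)}] If \textup{(F2)} and \textup{(F3)} also hold, then
$q(s)\to\infty$ as $s\to\infty$, and $g$ grows faster than every power.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity gives $f\ge0$, and hence the sign of $F$. For $s>0$, Taylor's formula gives
$f(s)=\int_0^s(s-r)f''(r)\dd r$ and $2F(s)=\int_0^s(s-r)^2f''(r)\dd r$. Therefore
\begin{equation}\label{eq:taylor}
P(s)=s\int_0^sr(s-r)f''(r)\dd r,\qquad
\Gamma(s)=2\int_0^sr\Bigl(1-\frac rs\Bigr)f''(r)\dd r .
\end{equation}
Also $sf'(s)-f(s)=\int_0^srf''(r)\dd r$. Since $f(s)>0$, the nonnegative function
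$f''$ does not vanish identically on $(0,s)$. This proves (i) for $s>0$. Splitting
the integral for $f(s)$ at $r=b$ and using \eqref{eq:taylor}, we get
\[
sf(s)\le f'(b)s^2+P(s)/b\qquad(s>0).
\]
Replacing $f(s)$ by $f(-s)$ replaces $P(s)$ by $P(-s)$. Thus $P\ge0$ and
$|sf(s)|\le C_bs^2+P(s)/b$ hold for negative $s$ as well. Part (ii) follows because
$|F(s)|\le|sf(s)|$ and $f(s)\le|sf(s)|+Cs^2$.

For (iii), note that $F(s)\to\infty$. For $s\ge s_*$, conditions (F3) and (F2) give
\[
\log F(s)\le\log F(\kappa s)-\log F(s)=\int_s^{\kappa s}\frac{q(r)}r\dd r
\le q(\kappa s)\log\kappa .
\]
Hence $q\to\infty$, and the claim about $g$ follows from \eqref{eq:relations}.
\end{proof}

\subsection{Solitary waves and the action}
We use the following one-dimensional inequality several times. Suppose that
$v\in H^1(\Omega)$ takes the value $h$, and let $0\le h_0<h$. If $\Omega=\T$, suppose
also that $\min v\le h_0$. Then $v$ crosses $(h_0,h)$ at least twice, so every
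continuous $\gamma\ge0$ satisfies
\begin{equation}\label{eq:crossing}
\int\gamma(v)|v_x|\dd x\ge2\int_{h_0}^h\gamma(s)\dd s .
\end{equation}

Assume (F1) and $g(s)\to\infty$ as $s\to\infty$. This covers all the nonlinearities
considered in this paper. For $c>0$, the equation $g(A)=c$ has a unique positive root
$A=A_c$, and $g'(A)>0$. The profile $Q_c$ is obtained by quadrature from
\begin{equation}\label{eq:first-integral}
(Q_c')^2=Q_c^2\bigl(c-g(Q_c)\bigr),\qquad Q_c(0)=A .
\end{equation}
The action can be written as
\begin{equation}\label{eq:action}
S_c(v)=\frac12\int\Bigl(v_x^2+v^2\bigl(c-g(v)\bigr)\Bigr)\dd x .
\end{equation}

\begin{lemma}\label{lem:soliton}
With $A=A_c$, we have
\begin{equation}\label{eq:d}
d(c)=X(Q_c)=2\int_0^As\sqrt{c-g(s)}\dd s\le A^2\sqrt c=A\sqrt{2F(A)} .
\end{equation}
If $v\in H^1(\R)$ and $\sup v=A$, then $S_c(v)\ge d(c)$. Under
\textup{(F1)--(F3)}, for all sufficiently large $c$,
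\begin{equation}\label{eq:massQ}
M(Q_c)\le\tfrac83A^2c^{-1/2},
\end{equation}
and the right-hand side tends to zero as $c\to\infty$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:d} follows from \eqref{eq:first-integral} and \eqref{eq:action}.
If $\sup v=A$, then $g(v)\le c$, and so $S_c(v)\ge\int|v|\sqrt{c-g(v)}\,|v_x|$. By
\eqref{eq:crossing}, this is at least $d(c)$.

The function $g(s)/s$ is bounded near $0$. By Lemma~\ref{lem:f}(iii), it is eventually
nondecreasing and tends to infinity. Hence $g(s)\le cs/A$ on $[0,A]$ when $c$ is
large, and
\[
M(Q_c)=2\int_0^A\frac{s\dd s}{\sqrt{c-g(s)}}
\le\frac{2A^2}{\sqrt c}\int_0^1\frac{y\dd y}{\sqrt{1-y}}=\frac{8A^2}{3\sqrt c}.
\]
Finally, $A^4/c=A^4/g(A)\to0$.
\end{proof}

\subsection{Local theory}

\begin{proposition}\label{prop:local}
Assume \textup{(F1)}, and if $\Omega=\T$ assume that $f$ is entire. Then
\eqref{eq:gkdv} is locally well-posed in $H^1(\Omega)$, with an existence time that
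depends only on $\|u_0\|_{H^1}$. On compact subintervals of $(T_-,T_+)$, the solution
is a limit in $C_tH^1_x$ of $H^\infty$ solutions, and it conserves $M$ and $E$. At a
finite endpoint of the lifespan, \eqref{eq:blowup} holds.
\end{proposition}

\begin{proof}
On $\T$, Molinet--Tanaka~\cite{MT} prove local well-posedness in $H^s$ for $s\ge2/3$
and entire $f$, with an existence time controlled by the $H^{2/3}$ norm.

On $\R$, the contraction argument of \cite{KPV} for the KdV equation applies, as we
briefly recall. For $T\le1$ set
\[
\|u\|_{Z_T}:=\|u\|_{L^\infty_TH^1_x}+\|u_x\|_{L^4_TL^\infty_x}
+\|u_{xx}\|_{L^\infty_xL^2_T}+\|u\|_{L^2_xL^\infty_T}.
\]
The Strichartz, smoothing and maximal function estimates of \cite{KPV} give
$\|e^{-t\partial_x^3}\varphi\|_{Z_T}\le C\|\varphi\|_{H^1}$. The Duhamel term is thus
bounded in $Z_T$ by $CT^{1/2}\|\partial_xf(u)\|_{L^2_TH^1_x}$. On the ball
$\|u\|_{Z_T}\le B$ we have $|f'(u)|\le C_B|u|$ and $|f''(u)|\le C_B$. Hence
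\[
\|\partial_xf(u)\|_{L^2_TH^1_x}\le C_B\Bigl(\|u_x\|_{L^\infty_TL^2_x}
+\|u\|_{L^2_xL^\infty_T}\|u_{xx}\|_{L^\infty_xL^2_T}
+\|u_x\|_{L^4_TL^\infty_x}\|u_x\|_{L^\infty_TL^2_x}\Bigr).
\]
Differences are estimated in the same way, so the Duhamel map is a contraction for
$T$ small in terms of $B$. Higher regularity persists by the same estimates and the
commutator bound
\[
\|\partial_x^{j}(f'(u)u_x)-f'(u)\partial_x^{j+1}u\|_{L^2}
\le C_{B,j}\|u_x\|_{L^\infty}\|u\|_{H^j}.
\]

In both cases, approximation by smooth data gives the conservation laws. At a finite
endpoint $\|u(t)\|_{H^1}\to\infty$. The second limit in \eqref{eq:blowup} then follows
from
\begin{equation}\label{eq:X-by-sup}
X(u)=2E(u)+\int u^2g(u)\dd x\le2E(u)+g(\sup u)M(u).\qedhere
\end{equation}
\end{proof}

\section{A bounded virial functional}\label{sec:virial}

Fix an even function $\phi\in C_c^\infty((-\frac12,\frac12))$ with $\phi\ge0$ and
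$\int\phi=1$. For $R\ge1$ put
\[
\phi_R(x):=R^{-1}\phi(x/R),\qquad
k_R(x):=\mathbf 1_{\{x>0\}}-\int_{-\infty}^x\phi_R(y)\dd y .
\]
Then $k_R$ is supported in $[-R/2,R/2]$, $|k_R|\le\frac12$, and $k_R'=\delta_0-\phi_R$.
When $\Omega=\T$ we only use $R=1$, and we convolve with the periodic extension of a
function. Define
\[
\cV_R(v):=\int v^2\,(k_R*v)\dd x .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:V-bound}
|\cV_R(v)|\le\tfrac12R^{1/2}M(v)^{3/2}.
\end{equation}

\begin{proposition}\label{prop:virial}
Let $u$ be a solution given by Proposition~\ref{prop:local}, with mass $M$. Then
\begin{equation}\label{eq:virial}
\frac{\mathrm d}{\mathrm dt}\cV_R(u)=\cD(u)+\cR_R(u),
\end{equation}
where $\cD$ is defined in \eqref{eq:D} and
\[
\cR_R(u):=\int(\phi_R*u)\bigl(3u_x^2-2uf(u)+2F(u)\bigr)\dd x
+\int u^2\,\bigl(\phi_R*f(u)\bigr)\dd x .
\]
For every $b\ge1$,
\begin{equation}\label{eq:error}
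|\cR_R(u)|\le C\Bigl(\sqrt{\frac MR}+\frac MR\Bigr)
\Bigl(X(u)+\frac1b\int P(u)\dd x+C_bM\Bigr),
\end{equation}
with $C$ independent of $b$ and $R$.
\end{proposition}

\begin{proof}
All three functionals in \eqref{eq:virial} are continuous on $H^1$. It is therefore
enough to prove the identity for smooth solutions and pass to the limit in its
integrated form. The two local conservation laws are
\begin{align*}
\partial_tu+\partial_xw&=0,& w&:=u_{xx}+f(u),\\
\partial_t(u^2)+\partial_xJ&=0,& J&:=2uu_{xx}-u_x^2+2uf(u)-2F(u).
\end{align*}
Since $k_R'=\delta_0-\phi_R$, we have $\partial_x(k_R*u)=u-\phi_R*u$ and
$\partial_t(k_R*u)=-w+\phi_R*w$. One integration by parts gives
\begin{equation}\label{eq:virial-raw}
\frac{\mathrm d}{\mathrm dt}\cV_R(u)=\int(uJ-u^2w)\dd x
+\int\bigl(u^2(\phi_R*w)-J\,(\phi_R*u)\bigr)\dd x .
\end{equation}
In the first integral,
\[
uJ-u^2w=u^2u_{xx}-uu_x^2+P(u)=\partial_x(u^2u_x)-3uu_x^2+P(u),
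\]
so this integral equals $\cD(u)$. In the second integral, write
$J=(u^2)_{xx}-3u_x^2+2uf(u)-2F(u)$. The terms $u^2(\phi_R*u_{xx})$ and
$(u^2)_{xx}(\phi_R*u)$ cancel after integration, and what remains is $\cR_R(u)$.

For \eqref{eq:error}, use $\|\phi_R*u\|_{L^\infty}\le C(M/R)^{1/2}$ and
$\|\phi_R*f(u)\|_{L^\infty}\le CR^{-1}\int f(u)$, and then apply
Lemma~\ref{lem:f}(ii).
\end{proof}

\section{Lower bounds for the virial derivative}\label{sec:lower}

The estimates in this section concern a fixed function $v$. They do not use the
equation.

\subsection{Moderate amplitude}

\begin{proposition}\label{prop:moderate}
Assume \textup{(F1)} and \textup{(F2)}. Let $A\ge2s_*$, and put $c:=g(A)$ and
$N:=q(A)-2$. Let $v\in H^1(\R)$ satisfy
\[
A<H:=\sup v\le\frac{NA}6 .
\]
\begin{enumerate}
\item[\textup{(a)}] If $S_c(v)\le0$, then $\cD(v)\ge-NA\,S_c(v)$.
\item[\textup{(b)}] If $q(A/2)\ge5000$ and $S_c(v)\le d(c)$, then
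$\cD(v)\ge NA\bigl(d(c)-S_c(v)\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Choice of the multiplier.}
For $\tau>0$ put $W_\tau(s):=c-g(s)+\tau\Gamma(s)$. By \eqref{eq:relations} and
\eqref{eq:action},
\begin{equation}\label{eq:combination}
S_c(v)+\tau\cD(v)=\frac12\int\Bigl((1-6\tau v)v_x^2+v^2W_\tau(v)\Bigr)\dd x .
\end{equation}
We take
\[
\tau:=\max_{A\le s\le H}\frac{g(s)-c}{\Gamma(s)},
\]
and let $h\in(A,H]$ be a point where the maximum is attained. For $s\ge A$ we have
$g(s)/\Gamma(s)=1/(s(q(s)-2))\le1/(NA)$. Hence
\begin{equation}\label{eq:tau}
0<\tau\le\frac1{NA}.
\end{equation}
In particular, $1-6\tau s\ge0$ for $s\le H$. We also have $W_\tau\ge0$ on
$(-\infty,H]$. On $[A,H]$ this is the definition of $\tau$, and for $s\le A$ it
follows from $g(s)\le c$ and $\Gamma(s)\ge0$. Finally, $W_\tau(h)=0$.

The right-hand side of \eqref{eq:combination} is thus nonnegative. Together with
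\eqref{eq:tau}, this proves (a). By the arithmetic--geometric mean inequality and
\eqref{eq:crossing}, we have more precisely
\begin{equation}\label{eq:I}
S_c(v)+\tau\cD(v)\ge2I,\qquad
I:=\int_0^hs\sqrt{(1-6\tau s)W_\tau(s)}\dd s .
\end{equation}
By \eqref{eq:tau}, part (b) will follow once we show that $2I\ge d(c)$.

\textit{Change of variable.}
For $s>0$ let $z=z(s):=s/(1+\tau s)$, so that $\int_z^sr^{-2}\dd r=\tau$. Since
$g(s)-g(z)=\int_z^s\Gamma(r)r^{-2}\dd r$, we obtain
\begin{equation}\label{eq:rho}
W_\tau(s)=c-g(z)+\rho,\qquad
\rho:=\int_z^s\frac{\Gamma(s)-\Gamma(r)}{r^2}\dd r .
\end{equation}
Here $\rho\ge0$ by Lemma~\ref{lem:f}(i). At $s=h$ this gives $g(z(h))\ge c$, that is,
$z(h)\ge A$. We may therefore change variables in $I$ and retain only
$0\le z\le A$. We have
\[
s\dd s=\frac{z\dd z}{(1-\tau z)^3},\qquad 1-6\tau s=\frac{1-7\tau z}{1-\tau z}.
\]
It follows that
\begin{equation}\label{eq:I2}
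I\ge\int_0^Az\,\Theta(\tau z)\sqrt{c-g(z)+\rho}\dd z,\qquad
\Theta(y):=\Bigl(\frac{1-7y}{(1-y)^7}\Bigr)^{1/2}.
\end{equation}
Put $n:=4998$. The hypothesis of (b) says that $q-2\ge n$ on $[A/2,\infty)$, and in
particular $N\ge n$. In \eqref{eq:I2} we have $0\le y=\tau z\le1/N$. Bernoulli's
inequality $(1-y)^{-7}\ge1+7y$ gives
\begin{equation}\label{eq:Theta}
\Theta(y)\ge\sqrt{1-49y^2}\ge1-49y^2\ge\tfrac12 .
\end{equation}
So the change of variable loses only a term of order $\tau^2$.

\textit{The gain from $\rho$.}
Let $A/2\le z\le A$. By \eqref{eq:relations}, $\Gamma(r)=r\,g(r)(q(r)-2)$. Condition
(F2) then gives $r\Gamma'(r)\ge n\Gamma(r)\ge n\Gamma(z)$ for $r\ge z$. Hence, for
$z\le r\le s$,
\[
\Gamma(s)-\Gamma(r)\ge n\Gamma(z)\log\frac sr\ge n\Gamma(z)\Bigl(1-\frac rs\Bigr)
\ge nz\Gamma(z)\Bigl(\frac1r-\frac1s\Bigr).
\]
Inserting this in \eqref{eq:rho}, we find
\[
\rho\ge\rho_0:=\frac n2\tau^2z\Gamma(z)=\frac n2\tau^2z^3g'(z).
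\]
Since $z\Gamma(z)\le A\Gamma(A)=NA^2c$, estimate \eqref{eq:tau} gives
$\rho_0\le nc/(2N)\le c$. Consequently
\begin{equation}\label{eq:gain}
\sqrt{c-g(z)+\rho}\ge\sqrt{c-g(z)}+\frac{\rho_0}{3\sqrt c}\qquad(A/2\le z\le A).
\end{equation}
Also $g(A/2)\le2^{-n}c\le c/2$ by \eqref{eq:relations}, and so
$\int_{A/2}^Az^4g'(z)\dd z\ge A^4c/32$.

We now use \eqref{eq:Theta} and \eqref{eq:gain} in \eqref{eq:I2}, and recall
\eqref{eq:d}. This yields
\begin{align*}
I&\ge\frac{d(c)}2-49\tau^2\sqrt c\int_0^Az^3\dd z
+\frac{n\tau^2}{12\sqrt c}\int_{A/2}^Az^4g'(z)\dd z\\
&\ge\frac{d(c)}2+\Bigl(\frac n{384}-\frac{49}4\Bigr)\tau^2A^4\sqrt c .
\end{align*}
The last coefficient is positive because $n>4704$. Thus $2I\ge d(c)$, which proves (b).
\end{proof}

\subsection{Large amplitude}
Let $v\in H^1(\Omega)$ have maximum $H>0$, and suppose that $M(v)\le H^2/4$. On $\T$,
this mass bound gives $\min v\le H/2$. On either domain, the Cauchy--Schwarz
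inequality and \eqref{eq:crossing} therefore imply
\begin{equation}\label{eq:XY}
\sqrt{X(v)Y(v)}\ge\int\sqrt{F(v_+)}\,|v_x|\dd x
\ge2\int_{H/2}^H\sqrt{F(s)}\dd s\ge H\sqrt{F(H/2)} .
\end{equation}
With (F3), this inequality locates the potential energy near the top of $v$.

\begin{proposition}\label{prop:large}
Assume \textup{(F1)--(F3)}. There is $H_0\ge1$, depending only on $f$, such that the
following holds. If $v\in H^1(\Omega)$ satisfies
\[
H:=\sup v\ge H_0,\qquad M(v)\le\frac{H^2}4,\qquad X(v)\le4Y(v),
\]
then
\begin{equation}\label{eq:large}
\int P(v)\dd x\ge24H\,Y(v)\ge6H\,X(v),\qquad \cD(v)\ge\frac12\int P(v)\dd x .
\end{equation}
\end{proposition}

\begin{proof}
Write $X=X(v)$, $Y=Y(v)$ and $a:=H/(2\kappa)$. By Lemma~\ref{lem:f}(iii), we can
choose $H_0\ge4\kappa^2$ so large that $a\ge s_*$ and $q(a)-2\ge96\kappa$ whenever
$H\ge H_0$. From $X\le4Y$, \eqref{eq:XY} and (F3),
\[
2Y\ge\sqrt{XY}\ge H\sqrt{F(\kappa a)}\ge HF(a).
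\]
Since $F(s)/s^2$ is nondecreasing,
\[
\int_{\{0<v<a\}}F(v)\dd x\le\frac{F(a)}{a^2}M(v)\le\kappa^2F(a)
\le\frac{2\kappa^2}HY\le\frac Y2 .
\]
Thus $\int_{\{v\ge a\}}F(v)\ge Y/2$. Using $P\ge0$, \eqref{eq:relations} and (F2), we get
\[
\int P(v)\dd x\ge(q(a)-2)\,a\int_{\{v\ge a\}}F(v)\dd x
\ge96\kappa\cdot\frac H{2\kappa}\cdot\frac Y2=24HY .
\]
The remaining claims follow from $X\le4Y$ and $3\int vv_x^2\le3HX$.
\end{proof}

\section{Finite-time blow-up}\label{sec:blowup}

\subsection{The threshold theorem}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
By Lemma~\ref{lem:f}(iii), we can choose $c_0$ such that, for every $c\ge c_0$, the
amplitude $A=A_c$ satisfies
\[
A\ge\max(2s_*,H_0),\qquad q(A/2)\ge5000 .
\]
Write $d=d(c)$, $S=S_c(u_0)<d$, $M=M(u_0)$ and $H(t)=\sup_xu(t,x)$. The function $H$
is continuous. By Lemma~\ref{lem:soliton} and conservation of $S_c$, it never equals
$A$. So $H(t)-A$ keeps its initial sign throughout the lifespan.

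If $H(0)<A$, then $g(u)\le c$ at all times, and \eqref{eq:action} gives $X(u)\le2S$.
This proves (i).

Suppose now that $H(0)>A$. We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:coercive}
\cD(u(t))\ge\delta\Bigl(1+X(u(t))+\int P(u(t))\dd x\Bigr)\qquad(T_-<t<T_+).
\end{equation}

\textit{Times with $A<H(t)\le4A$.}
Since $N=q(A)-2\ge24$, Proposition~\ref{prop:moderate}(b) applies and gives
$\cD(u(t))\ge NA(d-S)>0$. By \eqref{eq:X-by-sup}, $u(t)$ is bounded in $H^1$, and
hence in $L^\infty$, uniformly over these times. The bracket in \eqref{eq:coercive}
is therefore uniformly bounded, and \eqref{eq:coercive} holds for small $\delta$.

\textit{Times with $H(t)>4A$.}
Write $X=X(u(t))$ and $Y=Y(u(t))$. We have $M\le A^2\le H(t)^2/4$. Since $F\le0$ on
$(-\infty,0]$, the inequality $S<d$ gives $X\le2d+2Y$. By \eqref{eq:XY} and
\eqref{eq:d},
\[
(2d+2Y)Y\ge XY\ge16A^2F(A)\ge8d^2 .
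\]
Hence $Y\ge d$, and so $X\le4Y$. Proposition~\ref{prop:large} now gives
$\cD(u(t))\ge\frac12\int P(u(t))$ and $\int P(u(t))\ge\max(d,X)$. This completes the
proof of \eqref{eq:coercive}.

Take $b=1$ in \eqref{eq:error}, and fix $R$ so large that $|\cR_R(u(t))|$ is at most
half of the right-hand side of \eqref{eq:coercive}. Integrating \eqref{eq:virial} and
using \eqref{eq:V-bound}, we obtain
\[
\frac\delta2\int_{t_1}^{t_2}\bigl(1+X(u(t))\bigr)\dd t\le R^{1/2}M^{3/2}
\qquad(T_-<t_1<t_2<T_+).
\]
Thus the lifespan is bounded and $X(u(t))$ is integrable over it.
Proposition~\ref{prop:local} gives \eqref{eq:blowup}.
\end{proof}

\subsection{Negative energy}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Write $E=E(u_0)$ and $M=M(u_0)$. At a given time, let $H=\sup_xu$, $X=X(u)$ and
$Y=Y(u)$. Conservation of energy gives $|E|+X/2\le Y$. In particular $H>0$, and
\[
X\le2Y,\qquad E_*\le|E|\le Y\le\tfrac12g(H)\,m .
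\]
By taking $E_*$ large in terms of $m$, we can thus make $H$ as large as we wish,
uniformly in time. Once $H\ge\max(H_0,2\sqrt m)$, Proposition~\ref{prop:large}
applies. We use \eqref{eq:error} with $R=1$. By \eqref{eq:large} and $Y\ge E_*$,
\[
|\cR_1(u)|\le C(\sqrt m+m)\Bigl(\frac1{6H}+\frac1b+\frac{C_bm}{24HE_*}\Bigr)
\int P(u)\dd x .
\]
Choose first $b$ and then $E_*$ so that the factor in front of the integral is at most
$\frac14$. Then
\[
\frac{\mathrm d}{\mathrm dt}\cV_1(u)\ge\frac14\int P(u)\dd x\ge6HY\ge|E| .
\]
By \eqref{eq:V-bound}, the total increase of $\cV_1$ is at most $M^{3/2}$. This gives
the bound on $T_+-T_-$, and \eqref{eq:blowup} follows from
Proposition~\ref{prop:local}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:instability}]
Write $Q=Q_c$ and $A=A_c$. Take $c\ge c_0$ so large that \eqref{eq:massQ} holds and
$M(Q)\le A^2/64$. The equation for $Q$ gives
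\[
\frac{\mathrm d}{\mathrm d\lambda}S_c(\lambda Q)
=\int Q\bigl(\lambda f(Q)-f(\lambda Q)\bigr)\dd x .
\]
Since $f(s)/s$ is strictly increasing, this derivative has the sign of $1-\lambda$.
Hence $S_c(\lambda Q)<d(c)$ for $\lambda>0$, $\lambda\ne1$. For $\lambda\le8$ we also
have $M(\lambda Q)\le A^2$, so Theorem~\ref{thm:threshold} applies. The case
$\lambda=1$ is the solitary wave.

Let $\lambda>8$. Put $A':=\lambda A/8$ and $c':=g(A')\ge c$. Then
$M(\lambda Q)\le(A')^2$ and $\sup\lambda Q>A'$. By \eqref{eq:first-integral},
$|Q'|\le\sqrt c\,Q$. Thus $\lambda Q\ge\lambda A/2=4A'$ on an interval of length at
least $c^{-1/2}$. Using \eqref{eq:d} and \eqref{eq:massQ}, we find
\[
2S_{c'}(\lambda Q)\le\frac{\lambda^2A^2}{\sqrt c}
\Bigl(c+\frac83c'-\frac14g(4A')\Bigr).
\]
This is negative, because \eqref{eq:relations} gives $g(4A')\ge4^3c'$. We conclude by
applying Theorem~\ref{thm:threshold} with speed $c'$.
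\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Take $c=c_0$ and $A=A_c$. If $m_0\le\min(A^2,2d(c)/c)$, then $E(u_0)<0$ implies
\eqref{eq:sub}. The assumption on $f$ gives $F(s)\le Cs^6$ for all $s\le A$. If
$\sup u_0\le A$, the inequality $\|u_0\|_{L^\infty}^4\le M(u_0)X(u_0)$ would give
\[
E(u_0)\ge\Bigl(\frac12-Cm_0^2\Bigr)X(u_0)\ge0
\]
for small $m_0$. Hence $\sup u_0>A$, and Theorem~\ref{thm:threshold}(ii) applies.
\end{proof}

\section{Growth of the amplitude for pure powers}\label{sec:power}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Here $q\equiv p+1$, so (F2) holds with any $s_*>0$, and $N=p-1$. Put $A=A_c$. In case
(a), formula \eqref{eq:action} shows that $\sup_xu(t,x)>A$ at all times. In case (b),
the same conclusion follows from Lemma~\ref{lem:soliton} and continuity.

Suppose that $\sup_xu(t,x)\le NA/6$ for all $t\in[0,T_+)$. By \eqref{eq:X-by-sup},
the solution is bounded in $H^1$ on this interval, and so $T_+=\infty$. The
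corresponding part of Proposition~\ref{prop:moderate} gives $\cD(u(t))\ge\delta>0$
for all $t\ge0$. By \eqref{eq:error} and the $H^1$ bound, we can fix $R$ such that
$|\cR_R(u(t))|\le\delta/2$ for all $t\ge0$. Then \eqref{eq:virial} gives
$\cV_R(u(t))\to\infty$, which contradicts \eqref{eq:V-bound}.
\end{proof}

\begin{remark}
For a pure power, negative energy does not determine the sign of $\cD$ at larger
amplitudes. Take a plateau of height $1$ and length $\ell\gg1$, with edges of unit
width. Add a triangular spike of fixed height $H$, so narrow that it contributes
$\ell/(p+1)$ to $X$. As $\ell\to\infty$,
\[
E=-\frac{\ell}{2(p+1)}+O(1),\qquad
\cD=\frac{p-1-3(1+H/2)}{p+1}\,\ell+O(1).
\]
Both quantities are negative if $H\ge p$ and $\ell$ is large. A proof of blow-up for
pure powers along these lines would have to control such configurations by other
means.
\end{remark}

\end{document}
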